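\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\EE}{\mathcal{E}}
\DeclareMathOperator{\Var}{Var}

\title[Hyperelliptic flows]{Absence of mixing for every hyperelliptic locally Hamiltonian flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a locally Hamiltonian flow with non-degenerate fixed points is never mixing if its defining form is odd under a hyperelliptic involution which pairs saddles with equal exponents. This holds in every genus and without any Diophantine condition, and the ergodic components of positive area are even disjoint from all mixing flows. In particular, no flow of genus two whose fixed points are two isomorphic saddles is mixing, which answers in this class a question of Chaika and Wright. We obtain the same conclusion for symmetric logarithmic roofs over every ergodic symmetric interval exchange and, for every magnetic field, for Novikov's flow on the half-filled Fermi surface of the cubic lattice.
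\end{abstract}

\maketitle

\section{Main results}

Let $M$ be a closed connected oriented surface with a smooth area form $\omega$, and let $\eta$ be a smooth closed $1$-form on $M$. The vector field $X$ given by $\omega(X,\cdot)=\eta$ generates an area-preserving flow $(\varphi_t)_{t\in\R}$, called a \emph{locally Hamiltonian flow}. We always assume that the zeros of $\eta$ are non-degenerate and that at least one of them is a saddle. At a saddle $p$ the eigenvalues of $DX$ are $\pm\kappa(p)$, and we call $\kappa(p)>0$ the \emph{exponent} of $p$. By an \emph{ergodic component} we mean an invariant set of positive area on which the flow is ergodic. Two flows are \emph{disjoint} if the product measure is their only joining.

We say that the flow is \emph{hyperelliptic} if there is a smooth orientation-preserving involution $\iota$ of $M$ such that $M/\iota$ is a sphere and
\begin{equation}\label{eq:hyp}
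\iota^*\eta=-\eta,\qquad \kappa(\iota p)=\kappa(p)\quad\text{for every saddle }p.
\end{equation}
The involution need not preserve $\omega$. When it does, the second condition follows from the first. Such flows exist in every genus $g\ge2$: take for $\eta$ the real part of a holomorphic form with simple zeros on a hyperelliptic Riemann surface, and for $\omega$ any $\iota$-invariant area form.

\begin{theorem}\label{thm:main}
The restriction of a hyperelliptic locally Hamiltonian flow to any of its ergodic components is disjoint from all mixing flows. In particular, the flow is not mixing on any invariant set of positive area.
\end{theorem}

The point of this theorem is that it has no exceptional set. Nothing is assumed about the periods of $\eta$, and centers, saddle connections and failure of unique ergodicity are all allowed. In genus two the involution comes for free, and we get the following.

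\begin{theorem}\label{thm:genus2}
Assume that $M$ has genus two and that the only fixed points of $(\varphi_t)$ are two saddles with the same exponent. Then $(\varphi_t)$ is not mixing. If it is ergodic, then it is disjoint from all mixing flows.
\end{theorem}

Katok, Sinai and Stepin \cite{KSS} asked whether a flow of genus at least two with only non-degenerate saddles can be mixing. Such a flow is a special flow over an interval exchange transformation (IET), under a roof with symmetric logarithmic singularities. Kochergin proved absence of mixing for these roofs over almost every rotation \cite{Ko76}, and later over every irrational rotation \cite{Ko07}. In higher genus, Scheglov \cite{Sch} proved it for almost every flow of genus two with isomorphic saddles, and Ulcigrai \cite{Ul} for almost every minimal flow of any genus. Almost sure singularity of the spectrum was obtained in these two settings by Chaika, Fr\k{a}czek, Kanigowski and Ulcigrai \cite{CFKU} and by Fr\k{a}czek, Kanigowski and Ulcigrai \cite{FKU}, respectively.

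Much less is known about individual flows. For weak mixing, the genericity assumption was recently removed by Kanigowski, Okunev and Zelada \cite{KOZ}. For absence of mixing it cannot be removed in general, since Chaika and Wright \cite{CW} constructed a mixing example of genus five. They asked whether there is one of genus two. Theorem \ref{thm:genus2} gives a negative answer in the class studied in \cite{Sch,CFKU}. It says nothing about saddles with different exponents. Let us add that, when there are more than two saddles, \eqref{eq:hyp} forces an integer relation between the relative periods of $\eta$. All the flows in Theorem \ref{thm:main} then lie in a null set, to which the results of \cite{Ul,FKU} do not apply.

Our starting point is the work of Berk, Trujillo and Wu \cite{BTW} on skew products over arbitrary ergodic symmetric IETs. We borrow its main idea, which is to replace Diophantine conditions by two tools that are always available: the cancellation of antisymmetric Birkhoff sums along a return, and the partially rigid towers of Katok \cite{Ka}. For logarithmic roofs, the cancellation along symmetric orbit segments goes back to \cite{Sch,CFKU}.

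The main obstacle is to pass from the base of a tower to its other levels. In \cite{BTW} the function has bounded derivative and the mean value theorem suffices. Here the derivative behaves like $1/x$, and the obvious bound for its sum along a part of a tower is too large by a logarithm. In \cite{CFKU} this loss is absorbed by a Diophantine condition. We show in Proposition \ref{prop:incomplete} that, along a suitable sequence of scales, there is no loss at all. The proof rests on the fact that the cancellation holds along every first return to a symmetric pair of intervals (Lemma \ref{lem:jordan}). Since we cannot choose the good scales, we also need towers at every scale (Proposition \ref{prop:towers}).

The argument applies directly to the special flows of \cite{CFKU}. An IET of the intervals $[b_{j-1},b_j)$, where $0=b_0<\dots<b_m=1$, is \emph{symmetric} if it reverses their order.

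\begin{theorem}\label{thm:iet}
Let $T$ be an ergodic symmetric IET and let $r$ be a positive function such that
\[
r(x)=-a_j\log(x-b_{j-1})-a_j\log(b_j-x)+g(x)\qquad\text{for }x\in(b_{j-1},b_j),
\]
where $a_j\ge0$ and $g$ has bounded variation. Then the special flow over $T$ under $r$ is disjoint from all mixing flows.
\end{theorem}

Finally, we consider the model from which locally Hamiltonian flows originate \cite{No}. An electron with dispersion relation $\EE:\R^3/2\pi\Z^3\to\R$ in a constant magnetic field $\mathbf B$ moves on a level set of $\EE$ according to
\begin{equation}\label{eq:novikov}
\dot p=\nabla\EE(p)\times\mathbf B .
\end{equation}
This flow preserves the Euclidean area divided by $|\nabla\EE|$. The next result covers all directions of $\mathbf B$, including the chaotic ones (see \cite{Dy}), in which the motion does not reduce to genus one.

\begin{theorem}\label{thm:novikov}
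Let $\EE(p)=\cos p_1+\cos p_2+\cos p_3$ and $M=\{\EE=0\}$. For every $\mathbf B\neq0$, each ergodic component of the flow \eqref{eq:novikov} on $M$ is disjoint from all mixing flows.
\end{theorem}

\section{Interval exchange transformations}

\subsection{Notation and basic properties}
Let $I=[0,1)$ and denote the Lebesgue measure by $|\cdot|$. An IET is a bijection $T$ of $I$ together with a partition $\PP$ of $I$ into $d$ intervals, closed on the left and open on the right, on each of which $T$ is a translation. We allow $\PP$ to be finer than necessary, and we write $D$ for the set of left endpoints of its elements. We call $T$ \emph{aperiodic} if it has no periodic points. A periodic point has an interval of periodic points on its right, so every ergodic IET is aperiodic. We put $S_nf=\sum_{i=0}^{n-1}f\circ T^i$.

An interval $J$ is the \emph{base of a tower of height $h$} if the sets $T^iJ$, $0\le i<h$, are pairwise disjoint and each lies in an element of $\PP$. In this case $T^i$ is a translation on $J$ for $0\le i\le h$. We will use the following classical fact.

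\begin{lemma}[see \cite{Ka}]\label{lem:katok}
Every interval $J=[a,b)\subseteq I$ splits into at most $d+2$ intervals $J'$ such that the first return time to $J$ is a constant $q$ on $J'$, and $J'$ is the base of a tower of height $q$.
\end{lemma}

Given a positive integrable function $r$, the \emph{special flow} over $T$ under $r$ moves the points of $\{(x,v)\mid 0\le v<r(x)\}$ upwards with unit speed, with $(x,r(x))$ identified with $(Tx,0)$. Its ergodic components lie over the $T$-invariant sets of positive measure on which $T$ is ergodic.

\subsection{Towers at a prescribed scale}
The next statement is a version of Katok's construction. What it adds is item (iii), which bounds the width from below and the displacement from above in terms of the same, arbitrary, scale $1/n$.

\begin{proposition}\label{prop:towers}
Let $T$ be an aperiodic IET, let $A$ be a $T$-invariant set with $|A|>0$, and put $c=|A|/(3d(d+2))$. For every $n\ge1$ there exist intervals $J'\subseteq J$, integers $h\le q$ and a real number $\Delta$ such that
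\begin{enumerate}[(i)]
\item $J$ and $J'$ are bases of towers of heights $h$ and $q$, and every $x\in J'$ first returns to $J$ at time $q$, with $T^qx=x+\Delta$;
\item $h\,|A\cap J'|\ge c$ and $|A\cap J'|\ge c\,|J|$;
\item $|J|\ge \dfrac{c}{3dn}$ and $0<|\Delta|\le\dfrac{2}{cn}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\PP_n$ be the partition of $I$ into intervals whose left endpoints form the set $\bigcup_{|i|\le n}T^iD$. It has at most $3dn$ elements, and on each of them $T^i$ is a translation for $0\le i\le n$. An element of $T\PP_n$ belongs to $\PP_n$ unless it has an endpoint in $T^{n+1}D$ or an interior point in $T^{-n}D$. Thus all but at most $3d$ elements of $\PP_n$ are mapped by $T$ onto elements of $\PP_n$. By aperiodicity there are no cycles, so the elements of $\PP_n$ are the levels of at most $3d$ towers.

One of these towers, with base $J$ and height $h\le3dn$, satisfies $h|A\cap J|\ge|A|/(3d)$. Among the intervals given by Lemma \ref{lem:katok}, choose $J'$ with $|A\cap J'|\ge|A\cap J|/(d+2)$. This gives (i) and the first part of (ii). The second part follows from $h|J|\le1$, and the lower bound in (iii) from $|J|\ge c/h$. By aperiodicity, $\Delta\ne0$.

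It remains to bound $\Delta$. If $|J'|\le2/n$, then $|\Delta|\le|J|\le2/(cn)$. Otherwise, let $x$ be the midpoint of $J'$ and write $x_i=T^ix$. There are $0\le i<j\le n$ with $|x_j-x_i|\le1/n$. Since $T^i$ is a translation on $J'$, we have $x_j\in T^iJ'$. Hence $p=j-i$ satisfies $x_p\in J'$, and $\Delta'=x_p-x$ satisfies $|\Delta'|\le1/n$. In particular $q\le p\le n$. The points $x,x_p,x_q$ lie in $J$, so $x_{l+p}-x_l=\Delta'$ and $x_{l+q}-x_l=\Delta$ for $0\le l\le n$. Therefore
\[
q\Delta'=\sum_{l=0}^{q-1}(x_{l+p}-x_l)=\sum_{l=0}^{p-1}(x_{l+q}-x_l)=p\Delta,
\]
and $|\Delta|\le|\Delta'|\le1/n$.
\end{proof}

\section{Planar interval exchange transformations}

\subsection{Notation and basic properties}
A \emph{pairing} is a partition of $I$ into intervals $L_1^+,L_1^-,\dots,L_m^+,L_m^-$ with $|L_j^+|=|L_j^-|$. We write $L_j=L_j^+\cup L_j^-$, and we refine $\PP$ so that each of its elements lies in one of the $2m$ intervals. For $x\in L_j^+$ let $s(x)$ be the distance from $x$ to the left endpoint of $L_j^+$, and for $x\in L_j^-$ let it be the distance from $x$ to the right endpoint of $L_j^-$. Let $\rho$ be the involution which, for each $j$, exchanges the interiors of $L_j^+$ and $L_j^-$ and preserves $s$. It is a piecewise isometry of slope $-1$.

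An interval $K$ is \emph{positive} if it lies in the interior of some $L_j^+$. For such $K$ we set
\[
\widehat K=K\cup\rho K,\qquad e_K=\chi_K-\chi_{\rho K}.
\]
We say that an aperiodic IET with a pairing is \emph{planar} if there is a countable set $\mathcal N$ with the following property: whenever $K$ and $L$ are positive intervals and $x\in\widehat K\setminus\mathcal N$ first returns to $\widehat K$ at time $n$, we have
\begin{equation}\label{eq:planar}
|S_ne_L(x)|\le3 .
\end{equation}
This is a Denjoy--Koksma inequality restricted to antisymmetric functions. The name is explained by the next lemma, whose proof is in the spirit of the Poincar\'e--Bendixson theorem.

\begin{lemma}\label{lem:jordan}
Let $X$ be a smooth vector field on an oriented surface $N$, not necessarily compact. Let $\iota$ be a smooth involution of $N$ with finitely many fixed points, which maps orbits to orbits reversing their direction, and such that $N/\iota$ embeds in the sphere. Let $T$ be an aperiodic IET with a pairing. Assume that the interiors of the intervals $L_j^\pm$ are identified with disjoint arcs transversal to $X$, that $T$ is, outside a finite set, the first return map to their union, and that $\iota$ acts on them as $\rho$. Then $T$ is planar.
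\end{lemma}

\begin{proof}
Let $\pi:N\to N/\iota$ be the projection. It is a local diffeomorphism away from the fixed points of $\iota$, and it is injective on the union of the arcs $L_j^+$. Let $\mathcal N$ consist of the $T$-orbits of $D$ and of the finite exceptional set, together with the points whose $X$-orbit contains a fixed point of $\iota$. This set is countable.

Take $K,L,x,n$ as in \eqref{eq:planar} and let $\gamma$ be the orbit segment from $x$ to $T^nx$. The orbit of $x$ is not periodic. If it contained two points $z$ and $\iota z$, then $\iota$ would map it onto itself reversing its direction, and would have a fixed point on it. Hence $\pi$ is injective on $\gamma$. The arc $\pi\gamma$ meets $\pi K$ only at its two ends, so closing it by a subarc of $\pi K$ gives a Jordan curve $\Gamma$.

Suppose first that $L\cap K=\emptyset$. Then $\Gamma$ meets $\pi L$ exactly at the points $\pi(T^ix)$ with $0\le i<n$ and $T^ix\in\widehat L$, and it does so transversally. Since $\iota$ reverses orbits, the visits to $L$ and the visits to $\rho L$ give crossings of $\pi L$ in opposite directions. As $\Gamma$ separates the sphere, the directions alternate along $\pi L$. Thus $|S_ne_L(x)|\le1$.

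In general, $L$ is the union of $L\cap K$ and of at most two intervals disjoint from $K$. Only the term $i=0$ contributes to $S_ne_{L\cap K}(x)$, and \eqref{eq:planar} follows.
\end{proof}

For the rest of this section $T$ is planar. We enlarge $\mathcal N$ so that it is $T$-invariant and contains $D$ and all solutions of $T^ix=\rho x$, $i\in\Z$. It stays countable, because the two sides of this equation have opposite slopes. We call the points outside $\mathcal N$ \emph{generic}. At the visits of a generic orbit to $L_j$, the values of $s$ are positive and pairwise distinct.

Let $f_j$ be equal to $\pm1/s$ on $L_j^\pm$ and to $0$ outside $L_j$. Sums of $f_j$ along complete returns are controlled by their largest term.

\begin{lemma}\label{lem:complete}
Let $K$ be a positive interval and let $x\in\widehat K$ be a generic point which first returns to $\widehat K$ at time $n$. If $s(T^ix)\ge t>0$ for all $0\le i<n$ such that $T^ix\in L_j$, then $|S_nf_j(x)|\le3/t$.
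\end{lemma}

\begin{proof}
Let $L(u)$ be the set of interior points of $L_j^+$ with $s\le u$. At each of the points $T^ix$, $0\le i<n$, we have $f_j=\int_t^\infty e_{L(u)}\,u^{-2}\,du$. Now sum over $i$ and use \eqref{eq:planar}.
\end{proof}

\subsection{Incomplete Birkhoff sums}
We say that an orbit segment $x,Tx,\dots,T^{n-1}x$ is \emph{$\lambda$-isolated} if $x$ is generic and $(x-2\lambda,x+2\lambda)$ is the base of a tower of height $n$. The points of such a segment are at least $4\lambda$ apart and satisfy $s\ge2\lambda$. Let $W(\lambda)$ be the supremum of $|S_nf_j(x)|$ over all $j$ and all $\lambda$-isolated segments, with $W(\lambda)=0$ if there are none. The function $W$ is non-increasing, and the spacing alone gives $W(\lambda)=O(\lambda^{-1}\log\lambda^{-1})$. The following proposition removes the logarithm on average over the scales.

\begin{proposition}\label{prop:incomplete}
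For every $0<\varepsilon<1$,
\[
\int_\varepsilon^1W(\lambda)\,d\lambda\le3m\Big(17\log\frac1\varepsilon+4\Big).
\]
In particular, $\liminf_{\lambda\to0}\lambda W(\lambda)\le51m$.
\end{proposition}

We prove it after two lemmas. Fix $j$ and a generic orbit segment $x_0,\dots,x_{n-1}$, where $x_i=T^ix$. We call $x_i$ a \emph{visit} if $x_i\in L_j$. A visit is a \emph{forward record} if $s$ is smaller there than at all earlier visits of the segment, and a \emph{backward record} if $s$ is smaller there than at all later ones. The \emph{lowest} visit, at which $s$ is minimal, is both the last forward record and the first backward record. Cutting a segment at its records plays the role of the Ostrowski expansion for rotations.

\begin{lemma}\label{lem:records}
We have $|S_nf_j(x)|\le3\sum1/s(x_i)$, where the sum runs over all records.
\end{lemma}

\begin{proof}
The first and the last visit are records. Let $x_i$ and $x_{i'}$, $i<i'$, be consecutive records and let $u=\max\{s(x_i),s(x_{i'})\}$. At all visits strictly between them we have $s>u$. So $i'-i$ is the first return time of $x_i$ to $\widehat K$, where $K=\{y\in L_j^+\mid0<s(y)\le u\}$. By Lemma \ref{lem:complete}, $|S_{i'-i}f_j(x_i)|\le3/s(x_i)$. It remains to add these inequalities and the term given by the last visit.
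\end{proof}

\begin{lemma}\label{lem:count}
There is a measurable function $Q:(0,\infty)^2\to[0,\infty)$ such that
\begin{equation}\label{eq:Q}
\int_0^\infty Q(u,\lambda)\,d\lambda\le4\min\{4u,1\}\qquad\text{for all }u>0,
\end{equation}
and such that, for $\lambda\le u$, every $\lambda$-isolated segment has at most $1+Q(u,\lambda)$ records with $s\le u$.
\end{lemma}

\begin{proof}
For $y\in L_j$ let $k(y)$ be the least $k\ge1$, if there is one, such that $T^ky\in L_j$ and $s(T^ky)<s(y)$. Group the points $y$ according to the value $k=k(y)$ and to the elements of $\PP$ containing $y,Ty,\dots,T^ky$. The points with a given itinerary form an interval on which each $s\circ T^l$, $0\le l\le k$, is affine, and there the condition $k(y)=k$ is a system of linear inequalities. Hence the groups form a countable family $\KK$ of disjoint intervals. Note that $\KK$ depends neither on $\lambda$ nor on the segment.

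Let $K\in\KK$, with corresponding time $k$. If $K$ and $T^kK$ lie in the same one of the intervals $L_j^\pm$, then $s-s\circ T^k$ is a positive constant $\delta_K$ on $K$. Otherwise we put $\delta_K=\infty$. In this second case $s+s\circ T^k$ is a constant $2b$ on $K$, so that $s>b$ on $K$ and $s<b$ on $T^kK$. Set
\[
K_u=K\cap\{s\le2u\},\qquad w(K,u)=\min\{|K_u|,\delta_K\}.
\]

Take a $\lambda$-isolated segment with $\lambda\le u$, and let $R$ be the set of its forward records with $s\le u$, the lowest visit excluded. For $y\in R$, the next forward record is $T^{k(y)}y$. So $y$ lies in some $K\in\KK$, and we claim that
\begin{equation}\label{eq:w}
w(K,u)\ge\lambda .
\end{equation}
The spacing of the segment gives $\delta_K\ge4\lambda$. To bound $|K_u|$, replace $y$ by $y+e$ with $|e|<\lambda$. This does not change the itinerary up to time $k(y)$. Consider the non-zero differences $s(T^ly)-s(y)$ at the visits with $0<l\le k(y)$. They do not change if $T^ly$ and $y$ lie in the same one of the intervals $L_j^\pm$. The remaining differences all change by the same amount $\pm2e$. They are at least $4\lambda$ apart, so at most one of them has absolute value less than $2\lambda$. If there is one, we choose the sign of $e$ that moves it away from zero. Then no difference changes sign, and $y+e\in K$. Thus $K$ contains an interval of length $\lambda$ with endpoint $y$, on which $s\le u+\lambda\le2u$. This proves \eqref{eq:w}.

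The values of $s$ decrease along the forward records. Hence the points of $R\cap K$ are at least $\delta_K$ apart if $\delta_K<\infty$, and there is at most one of them if $\delta_K=\infty$. When $R\cap K\neq\emptyset$ we get
\[
\#(R\cap K)\le1+\frac{|K_u|}{\delta_K}\le\frac{2|K_u|}{w(K,u)} .
\]
By \eqref{eq:w},
\[
\#R\le Q^+(u,\lambda):=\sum_{K\in\KK,\ w(K,u)\ge\lambda}\frac{2|K_u|}{w(K,u)} .
\]
The sets $K_u$ are disjoint subsets of $L_j\cap\{s\le2u\}$, so
\[
\int_0^\infty Q^+(u,\lambda)\,d\lambda=2\sum_{K\in\KK}|K_u|\le2\min\{4u,1\}.
\]
The same argument with $T^{-1}$ in place of $T$ gives a function $Q^-$ for the backward records, and we take $Q=Q^++Q^-$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:incomplete}]
Fix $j$. By Lemmas \ref{lem:records} and \ref{lem:count}, every $\lambda$-isolated segment satisfies
\[
\frac13|S_nf_j(x)|\le\int_\lambda^\infty\#\{\text{records with }s\le u\}\,\frac{du}{u^2}
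\le\frac1\lambda+\int_\lambda^\infty Q(u,\lambda)\,\frac{du}{u^2}.
\]
The right-hand side does not depend on the segment. By Tonelli's theorem and \eqref{eq:Q}, its integral over $\lambda\in[\varepsilon,1]$ is at most
\[
\log\frac1\varepsilon+\int_\varepsilon^\infty4\min\{4u,1\}\,\frac{du}{u^2}\le17\log\frac1\varepsilon+4 .
\]
Summing over $j$ gives the first assertion, and the second follows by letting $\varepsilon\to0$.
\end{proof}

\section{The disjointness criterion}

Partial rigidity of the base, together with bounded oscillation of the Birkhoff sums of the roof, is the classical obstruction to mixing found by Kochergin \cite{Ko76} and Katok \cite{Ka}. Fr\k{a}czek and Lema\'nczyk \cite{FL} showed that it leads to disjointness from mixing flows. The following is a variant of their criterion, which we prove in the form that we need.

\begin{proposition}\label{prop:criterion}
Let $T$ be an IET, let $r$ be a positive integrable function, and let $A$ be an invariant set with $|A|>0$ on which $T$ is ergodic. Assume that there are sets $E_k\subseteq I$, integers $q_k\to\infty$, real numbers $\Delta_k\to0$ and $t_k$, and a constant $C$ such that
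\begin{enumerate}
\item $\liminf_{k}|A\cap E_k|>0$ and $|E_k\triangle TE_k|\to0$;
\item $T^{q_k}x=x+\Delta_k$ for $x\in E_k$;
\item $|S_{q_k}r(x)-t_k|\le C$ for $x\in E_k$.
\end{enumerate}
Then the special flow over $T|_A$ under $r$ is disjoint from all mixing flows.
\end{proposition}

\begin{proof}
Denote this special flow by $(Z,\nu,(\varphi_t))$, with $\nu(Z)=1$. By the ergodic theorem, (1) and (3), we have $t_k\to\infty$.

Fix $\varepsilon>0$ and cover $[-C,C]$ by a finite Lipschitz partition of unity with supports of diameter at most $\varepsilon$. After passing to a subsequence and adding a constant to $t_k$, we obtain a Lipschitz function $\zeta:\R\to[0,1]$, supported in $[-\varepsilon,\varepsilon]$, such that the integrals over $A$ of
\[
g_k=\chi_{E_k}\cdot\zeta(S_{q_k}r-t_k)
\]
stay away from zero. On $E_k$ we have $S_{q_k}r(Tx)-S_{q_k}r(x)=r(x+\Delta_k)-r(x)$. Together with (1) and the continuity of translations in $L^1$, this gives $\|g_k\circ T-g_k\|_1\to0$. Regard $g_k$ as a function on $Z$ which depends only on the base point. Then $g_k\circ\varphi_t-g_k\to0$ in $L^2(\nu)$ for every $t$, and the same holds with $g_k\circ\varphi_{-t_k}$ in place of $g_k$. By ergodicity, along a further subsequence both sequences converge weakly to the constant $\beta=\lim\int g_k\,d\nu$. Since $r>0$, we have $\beta>0$.

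Let $\mu$ be a joining of $(\varphi_t)$ with a mixing flow $(Y,\nu',(\psi_t))$. Let $F$ be a bounded real function on $Z$ with $|F\circ\varphi_t-F|\le|t|$ for all $t$. Averaging over short times shows that multiples of such functions are dense in $L^2(\nu)$. Let $G$ be a real function on $Y$ with $|G|\le1$ and $\int G\,d\nu'=0$. Consider
\begin{align*}
U_k&=\int g_k(z)F(\varphi_{t_k}z)G(\psi_{t_k}y)\,d\mu(z,y),\\
U_k'&=\int g_k(z)F(z)G(\psi_{t_k}y)\,d\mu(z,y).
\end{align*}
The invariance of $\mu$ and the weak convergence of $g_k\circ\varphi_{-t_k}$ give $U_k\to\beta\int F\otimes G\,d\mu$.

Let $(x,v)\in Z$ with $g_k(x)>0$. Outside a set of measure $o(1)$ we have $v<r(x+\Delta_k)$. Then the flow takes $(x,v)$ to $(x+\Delta_k,v)$ in time $S_{q_k}r(x)$, which differs from $t_k$ by at most $\varepsilon$. Hence $|F(\varphi_{t_k}(x,v))-F(x+\Delta_k,v)|\le\varepsilon$. By the continuity of translations in $L^1(\R^2)$, we get $\limsup|U_k-U_k'|\le\beta\varepsilon$.

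Next, for $R>0$ put $\Phi_R(z,y)=\frac1R\int_0^RF(\varphi_tz)G(\psi_ty)\,dt$. Since $\mu$ is invariant and $g_k$ is asymptotically invariant,
\[
U_k'=\int g_k(z)\Phi_R(z,\psi_{t_k}y)\,d\mu(z,y)+o(1).
\]
By mixing, $\int F_1(z)G_1(\psi_{t_k}y)\,d\mu\to\int F_1\,d\nu\int G_1\,d\nu'$ for all bounded $F_1,G_1$. Applying the Cauchy--Schwarz inequality and expanding $\Phi_R^2$, we obtain
\[
\limsup_k|U_k'|^2\le\int\Phi_R^2\,d(\nu\otimes\nu')
\le\frac{\|F\|_\infty^2}{R^2}\int_0^R\!\!\int_0^R|\langle G\circ\psi_{t-t'},G\rangle|\,dt\,dt' .
\]
The right-hand side tends to $0$ as $R\to\infty$, so $U_k'\to0$.

Altogether $|\int F\otimes G\,d\mu|\le\varepsilon$. Since $\varepsilon$ is arbitrary, $\mu=\nu\otimes\nu'$.
\end{proof}

\section{Proofs of main results}

All four theorems are deduced from one statement about planar IETs. We prove it first, and then check its assumptions in each setting.

\begin{proposition}\label{prop:planarflow}
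Let $T$ be a planar IET and let $r=r_0+r_1$ be positive, where $r_0=-a_j\log s$ on $L_j$ for some $a_j\ge0$ and $r_1$ has bounded variation. Then every ergodic component of the special flow over $T$ under $r$ is disjoint from all mixing flows.
\end{proposition}

\begin{proof}
Let $A$ be the base of the component and let $c$ be as in Proposition \ref{prop:towers}. Note that $r_0'=-\sum_ja_jf_j$. By Proposition \ref{prop:incomplete} there are $\lambda_k\to0$ with $W(\lambda_k)=O(1/\lambda_k)$. Here and below, implied constants do not depend on $k$, and we mostly omit this index.

For large $k$, apply Proposition \ref{prop:towers} with $n=\lfloor c^2/(24d\lambda)\rfloor$ and put $\theta=c|J|/4$. By (iii),
\begin{equation}\label{eq:scale}
\theta\ge2\lambda,\qquad0<|\Delta|=O(\lambda).
\end{equation}
Let $J_*\subseteq J$ and $J'_*\subseteq J'$ be the sets of points at distance at least $\theta$ from the endpoints of $J$ and of $J'$, respectively. Both $J'_*$ and $J'_*+\Delta$ lie in $J_*$. We verify the assumptions of Proposition \ref{prop:criterion} for
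\[
E=\bigsqcup_{i=0}^{h-1}T^iJ'_* .
\]

For fixed $q$ the function $T^qx-x$ takes finitely many values, so \eqref{eq:scale} implies $q_k\to\infty$. Hence $|E\triangle TE|\le2|J'|\le2/q\to0$. By (ii) we have $2\theta\le|A\cap J'|/2$, and so $|A\cap E|\ge c/2$. This is condition (1). If $x=T^iy$ with $y\in J'_*$ and $0\le i<h$, then $T^qx=T^i(y+\Delta)=x+\Delta$, which is condition (2).

We check condition (3) first on the base. Let $y\in J'_*$ be generic. The points $T^iy$, $0\le i<q$, satisfy $s\ge\theta$ and are at least $|J'|\ge c|J|$ apart. So at most $1+1/c$ of them lie in $\rho J$, and the segment splits into at most $2+1/c$ first returns to $\widehat K$, where $K$ is whichever of the intervals $\mathring J$ and $\rho\mathring J$ is positive. Lemma \ref{lem:complete} gives $|S_qr_0'(y)|=O(1/|J|)$, and by continuity this holds on all of $J'_*$. Thus the oscillation of $S_qr_0$ on $J'_*$ is $O(1)$. The oscillation of $S_qr_1$ is at most $\Var r_1$, because the intervals $T^iJ'$ are disjoint. Hence there is $t_k$ with
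\begin{equation}\label{eq:base}
S_qr(y)=t_k+O(1)\qquad\text{for }y\in J'_* .
\end{equation}

Now let $x=T^iy$ with $y\in J'_*$ and $0<i<h$. Then
\[
S_qr(x)-S_qr(y)=S_ir(y+\Delta)-S_ir(y).
\]
The contribution of $r_1$ to the right-hand side is at most $\Var r_1$, because the levels over $J$ are disjoint. By \eqref{eq:scale}, the segment of length $i$ starting at any generic point of $J_*$ is $\lambda$-isolated. So $|S_ir_0'|\le W(\lambda)\sum_ja_j$ on $J_*$, and the mean value theorem gives
\[
|S_ir_0(y+\Delta)-S_ir_0(y)|=O(\lambda W(\lambda))=O(1).
\]
Together with \eqref{eq:base} this proves condition (3), and Proposition \ref{prop:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use two standard facts (see \cite{Zo} and \cite[Section 7]{CF}). First, $M$ is a finite union of invariant subsurfaces bounded by saddle connections, each of which is either filled by periodic orbits and centers, or is a minimal component. Second, the first return map to a finite union of transversal arcs, parametrized by $\eta$, is an IET. Let $M'$ be the union of the minimal components. It contains every ergodic component up to a null set. By \eqref{eq:hyp}, and since $\iota$ preserves the orientation, $\iota$ maps orbits to orbits reversing their direction. In particular $\iota M'=M'$.

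At a fixed point of $\iota$ we have $D\iota=-\mathrm{Id}$, so there are finitely many such points. None of them is a zero of $\eta$. Indeed, the local primitive of $\eta$ vanishing at such a zero would be odd under $\iota$, and its Hessian would vanish. Thus the saddles come in pairs $\{p,\iota p\}$. Near one saddle of each pair choose Morse coordinates $(\xi_1,\xi_2)\in[-b,b]^2$ with $\eta=d(\xi_1\xi_2)$, and carry them by $\iota$ to the other saddle, where $\eta=-d(\xi_1\xi_2)$. We take $b$ so small that all these squares are disjoint.

Fix $0<\ell<b^2$. By a \emph{sector} we mean the part of a quadrant of one of the squares where $0<|\xi_1\xi_2|<\ell$. Its \emph{diagonal} is the arc $|\xi_1|=|\xi_2|$, which is transversal to the flow. If $\ell$ is small, then no saddle connection meets a sector, so each sector is either contained in $M'$ or disjoint from it. Every minimal component contains a sector. Let $T$ be the first return map to the union of the diagonals contained in $M'$. After placing them side by side and rescaling, $T$ is an aperiodic IET.

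Normalize the local primitives of $\eta$ to vanish at the saddles. The involution $\iota$ exchanges each diagonal on which the primitive is positive with one on which it is negative, and it preserves $|\xi_1\xi_2|$. This defines a pairing, for which $\rho=\iota$ and $s$ is a constant multiple of $|\xi_1\xi_2|$. By Lemma \ref{lem:jordan}, $T$ is planar.

Slide each diagonal backwards along the flow to the side of the square through which orbits enter its sector. This does not change $T$, and it represents the flow on $M'$ as a special flow over $T$. The roof is the time $\tau$ needed to cross the sector, plus the time needed to reach the next one. The second term is piecewise smooth up to the endpoints, since the corresponding orbit segments stay away from the fixed points.

To compute $\tau$, write $\omega=\pm V\,d\xi_1\wedge d\xi_2$ near the saddle $p$, with $V>0$. Then $X=\pm(\xi_1,-\xi_2)/V$, so $V(0,0)=1/\kappa(p)$. In the first quadrant, on the orbit $\xi_1\xi_2=u$, we have $\tau(u)=\int_{u/b}^bV(\xi,u/\xi)\,d\xi/\xi$. Differentiating and substituting $v=u/\xi$ gives
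\[
u\,\tau'(u)=-V(u/b,b)+\int_{u/b}^b\partial_2V(u/v,v)\,dv=-V(0,0)+O(u|\log u|),
\]
because $\partial_2V(u/v,v)=\partial_2V(0,v)+O(u/v)$. So $\tau(u)+\kappa(p)^{-1}\log u$ has an integrable derivative, and hence bounded variation. The other quadrants are treated in the same way. Since $\kappa(\iota p)=\kappa(p)$, paired diagonals carry the same coefficient, and the roof has the form required in Proposition \ref{prop:planarflow}. This proves the first assertion.

An invariant set of positive area on which the flow is mixing would be an ergodic component disjoint from itself. The diagonal joining shows that this is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:genus2}]
We may assume that the flow is ergodic, so that it has a dense forward orbit. We use Calabi's theorem \cite{Ca}: a closed $1$-form with non-degenerate zeros on a closed manifold is harmonic for some Riemannian metric, provided that through every point where it does not vanish there passes a smooth closed curve on which it is positive.

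Let $z$ be such a point and take a short arc through $z$ on which $\eta$ is positive. The dense orbit meets this arc at a point $z_+$ beyond $z$, and at a later time at a point $z_-$ before $z$. Follow the arc from $z_-$ to $z_+$ and then the orbit back to $z_-$. Tilting the orbit segment slightly and rounding the corners gives the required curve.

Hence $\eta$ is the real part of a holomorphic $1$-form for some complex structure on $M$. A Riemann surface of genus two has a holomorphic involution $\iota$ whose quotient is the sphere, and $\iota^*$ acts as $-1$ on holomorphic $1$-forms. So $\iota^*\eta=-\eta$. The second condition in \eqref{eq:hyp} holds because the two saddles have the same exponent, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iet}]
Let $L_j^+$ and $L_j^-$ be the left and right halves of $I_j=[b_{j-1},b_j)$. Then $\rho$ reflects each $I_j$ in its midpoint, $r$ has the form required in Proposition \ref{prop:planarflow}, and the symmetry of $T$ reads $T\rho x=1-x$.

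Consider the rectangle $(0,1)\times(-1,1)$. For each $j$ attach to it a band $\mathring I_j\times[0,1]$, gluing the point $(x,0)$ of the band to the point $(x,1)$ of the top side and the point $(x,1)$ of the band to the point $(Tx,-1)$ of the bottom side. We get an open surface $N$ with a vertical vector field, and $T$ is the first return map to the midlines $\mathring I_j\times\{1/2\}$. Since $T\rho x=1-x$, the half-turns of the rectangle and of the bands about their centers fit together into an involution $\iota$ of $N$. It has $m+1$ fixed points, reverses the vertical direction and acts on the midlines as $\rho$. The quotient $N/\iota$ is a disc with $m$ discs attached, each along a single arc, so it is a disc. By Lemma \ref{lem:jordan}, $T$ is planar, and Proposition \ref{prop:planarflow} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:novikov}]
The critical values of $\EE$ are $\pm1$ and $\pm3$. The set $\{\EE\le0\}$ contains one minimum, three critical points of index one and no other critical points. Thus $M$ is a connected surface of genus three. If $\omega$ is the Euclidean area form divided by $|\nabla\EE|$, with $M$ oriented by $\nabla\EE$, then \eqref{eq:novikov} is the locally Hamiltonian flow of $\eta=-\mathbf B\cdot dp$.

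The map $\iota(p)=(\pi,\pi,\pi)-p$ satisfies $\EE\circ\iota=-\EE$ and $(\nabla\EE)\circ\iota=\nabla\EE$. So it preserves $M$ and $\omega$, and $\iota^*\eta=-\eta$. Its eight fixed points lie on $M$, and by the Riemann--Hurwitz formula $M/\iota$ is a sphere.

It remains to examine the zeros of $\eta$. They are the points where $\nabla\EE$ is parallel to $\mathbf B$, and a zero is a non-degenerate saddle if the Gaussian curvature is negative there. Put $y_i=\cos p_i$, so that $y_1+y_2+y_3=0$ on $M$. The curvature multiplied by $|\nabla\EE|^4$ equals
\[
(1-y_1^2)y_2y_3+(1-y_2^2)y_1y_3+(1-y_3^2)y_1y_2=-\tfrac12(y_1^2+y_2^2+y_3^2).
\]
This is negative except where $y_1=y_2=y_3=0$, and at those points $\nabla\EE=(\pm1,\pm1,\pm1)$. If $\mathbf B$ is not parallel to one of these vectors, then all zeros are non-degenerate saddles, there are four of them by the Poincar\'e--Hopf formula, and Theorem \ref{thm:main} applies. If it is, then one of the functions $\pm p_1\pm p_2\pm p_3 \bmod 2\pi$ is a first integral whose level sets have zero area in $M$, and there are no ergodic components at all.
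\end{proof}

\end{document}
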